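\documentclass[a4paper, 11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\supp}{\mathrm{supp}}

\title{\vspace{-\baselineskip}\sffamily\bfseries The Hasse principle for Kummer varieties of product type over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global function field of odd characteristic. We prove unconditionally the Hasse principle for the K3 surfaces $z^2 = g_1(x)g_2(y)$ over $K$, where $g_1$ and $g_2$ are sufficiently general quartics, and for their analogues in every dimension.
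\end{abstract}

\section{Introduction}
Skorobogatov has conjectured that the Brauer--Manin obstruction explains every failure of the Hasse principle on a K3 surface over a number field, see \cite[Conjecture 14.3.12]{CTS21}. Much of the evidence comes from the Kummer surfaces $z^2 = g_1(x)g_2(y)$ with $g_1$ and $g_2$ quartic. Skorobogatov and Swinnerton-Dyer \cite{SSD} studied them when the Jacobians of the curves $y^2 = g_i(x)$ have rational $2$-torsion, and Harpaz and Skorobogatov \cite{HS} treated quartics with Galois group $S_4$. Further cases are due to Harpaz \cite{Har} and Morgan \cite{Mor}.

These works construct quadratic twists with small Selmer groups. To turn a Selmer class into a rational point, they assume that Tate--Shafarevich groups are finite. Over $\Q$, Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26} have very recently removed this assumption for surfaces of product type, using the new converse theorem for elliptic curves of Selmer corank at most one \cite{OAI}.

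We study the same problem over a global function field $K$ of odd characteristic. There the finiteness assumption amounts to the Tate conjecture for elliptic surfaces, which is open. Let $n \geq 2$ and let $g_1, \dots, g_n \in K[x]$ be separable quartics. Let $X$ be a smooth projective model of the affine variety
\begin{equation}
\label{eKummer}
z_i^2 = g_1(x_1) g_i(x_i) \neq 0 \qquad (2 \leq i \leq n).
\end{equation}
One such model is the Kummer variety attached to the product of the curves $y^2 = g_i(x)$, which is a K3 surface for $n = 2$.

Call a quartic $g$ \emph{smooth} at a place $v$ if its coefficients are $v$-integral and the reduction of the binary form $z^4 g(x/z)$ has exactly four distinct roots in $\mathbb{P}^1$. Call it \emph{nodal} at $v$ if the same holds with three in place of four.

\begin{theorem}
\label{tMain}
Let $K$ be a global function field of odd characteristic. Suppose that
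\begin{enumerate}
\item[$(i)$] each $g_i$ has Galois group $S_4$, and the Galois group of $g_1 \cdots g_n$, viewed inside $S_4^n$, contains $A_4^n$;
\item[$(ii)$] for each $i$ there is a place $w_i$ at which $g_i$ is nodal and every other $g_j$ is smooth.
\end{enumerate}
If $X(K_v) \neq \emptyset$ for all places $v$ of $K$, then $X(K)$ is Zariski dense in $X$.
\end{theorem}

For $n = 2$, the second half of $(i)$ says that the two cubic resolvent fields are not isomorphic. Both hypotheses hold generically, which leads to the following statement.

\begin{corollary}
\label{cMain}
Fix an odd prime power $q$ and $n \geq 2$. Among the tuples $g_1, \dots, g_n \in \FF_q[t, x]$ of degree at most $4$ in $x$ and at most $N$ in $t$, the proportion for which $X$ satisfies the Hasse principle over $\FF_q(t)$ tends to $1$ as $N \to \infty$.
\end{corollary}

\subsection{Comparison with the literature}
The closest earlier result is \cite[Theorem A]{HS}. It concerns two $S_4$-quartics over a number field, with places $w_1, w_2 \nmid 6$ at which they are integral and $\mathrm{val}_{w_j}(\mathrm{disc}\, g_i) = \delta_{ij}$. These conditions imply $(i)$ and $(ii)$. Theorem \ref{tMain} thus gives the function field analogue of that theorem, with weaker conditions on the quartics and with no assumption on Tate--Shafarevich groups.

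Over function fields, Colliot-Th\'el\`ene \cite{CT} carried out Swinnerton-Dyer's method for diagonal cubic surfaces. The elliptic curves there are isotrivial, so their Tate--Shafarevich groups are known to be finite; ours are not isotrivial. Tian \cite{Tian} proved by geometric methods that the Brauer--Manin obstruction is the only one for quartic del Pezzo surfaces in odd characteristic. We know of no earlier unconditional Hasse principle for the surfaces \eqref{eKummer} over a function field. Our argument does not cover quartics with reducible cubic resolvent, or Kummer surfaces of simple abelian surfaces.

The proof goes through central derivatives of $L$-functions. Ulmer \cite{Ulm05} obtains non-vanishing twists in great generality after an extension of the constant field, which we cannot allow. Over a fixed $\FF_q(t)$, Comeau-Lapointe \cite{CL} shows that a positive proportion of the quadratic twists of one curve have analytic rank one, and Bui, Florea, Keating and Roditty-Gershon \cite{BFKR} treat two curves at once. These results do not control the $2$-Selmer groups of the twists they produce. Over $\Q$, Kriz and Nordentoft \cite{KN} prove simultaneous non-vanishing for twists of several curves whose central values are all non-zero to begin with. Our task is to find such a common starting point.

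\subsection{Method of proof}
Let $E_i$ be the Jacobian of $y^2 = g_i(x)$, and let $\alpha_i \in H^1(K, E_i[2])$ be the class of this $2$-covering. Following \cite{HS} and the twisting technique of Mazur and Rubin \cite{MR}, we first pass to a quadratic twist with $\Sel_2(E_i) = \langle \alpha_i \rangle$ for all $i$. A theorem of Qiu \cite{Qiu} supplies a point of infinite order on any elliptic curve over $K$ of analytic rank one. It is therefore enough to prove the following.

\begin{theorem}
\label{tNV}
Let $E_1, \dots, E_n$ be non-isotrivial elliptic curves over $K$ of odd analytic rank. Suppose that some element of $G_K$ acts with order $3$ on every $E_i[2]$. Then there are infinitely many quadratic characters $\chi$ such that, for all $i$, the twist $E_i^\chi$ has analytic rank one and $\Sel_2(E_i^\chi) = \Sel_2(E_i)$.
\end{theorem}

We twist only at places whose Frobenius has order $3$ on every $E_i[2]$. Such twists preserve the Selmer groups and form an $\FF_2$-vector space $V$. After normalization by units, the central derivatives become functions $F_i \colon V \to \Z_2$ whose signed sum over any cube of dimension $s$ is divisible by $2^s$. This is a version of the horizontal $p$-adic $L$-functions of \cite{KN}. Signed sums over cubes of twists are also the basis of Smith's method \cite{Smi}, and Koymans, Pagano and Shusterman \cite{KPS} use them to prove non-vanishing of $L$-functions $2$-adically over a fixed finite field.

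We have to show that $F_1 \cdots F_n \neq 0$. The explicit formula, used as in \cite{Bru, HB}, shows that no single $F_i$ vanishes on a coset of finite index in $V$. By itself this leaves open the possibility that the $F_i$ have disjoint supports. The congruences exclude it: we prove that, for functions satisfying them, the property of vanishing on no such coset passes to products. To do so we use Ramsey's theorem to find cubes on which two given functions are nearly symmetric. In the limit they become $2$-adic analytic functions of one variable, and these have no zero divisors.

\subsection{Layout of the paper}
Section \ref{sPrelim} states the results that we quote. Section \ref{sSelmer} carries out the descent. Section \ref{sCubes} proves the statement about products and involves no arithmetic. Section \ref{sSilent} proves Theorem \ref{tNV} and then deduces Theorem \ref{tMain} and Corollary \ref{cMain}.

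\section{Preliminaries}
\label{sPrelim}
\subsection{Notation}
Throughout, $q$ is an odd prime power and $K$ is the function field of a smooth, projective, geometrically connected curve of genus $g_K$ over $\FF_q$. We adopt the following conventions:
\begin{itemize}
\item $G_K$ is the absolute Galois group of $K$, and $q_v := q^{\deg v}$ for a place $v$;
\item quadratic characters are allowed to be trivial, and we identify them with characters of the id\`ele class group and with classes in $K^\ast/K^{\ast 2}$;
\item $\chi_v$ is the local component of $\chi$ at $v$, while $\chi(v)$ is its value at Frobenius if $\chi$ is unramified at $v$ and is $0$ otherwise;
\item for an elliptic curve $E/K$ we identify $E^\chi[2]$ with $E[2]$, so that all the groups $\Sel_2(E^\chi)$ lie in $H^1(K, E[2])$;
\item $L(E, u) = \prod_v P_v(u^{\deg v})^{-1}$, where $P_v(T) = 1 - a_v T + q_v T^2$ at good places and $P_v(T) = 1 - a_v T$ at bad places, and the analytic rank $r(E)$ is the order of vanishing at $u = 1/q$;
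\item a non-empty finite set of places $S$ is \emph{large} if the ring of $S$-integers $O_S$ is a principal ideal domain; every finite set is contained in a large one;
\item for $S$ large, $K_S$ is the finite extension obtained by adjoining square roots of all elements of $O_S^\ast$, and $\pi_v$ is a generator of the prime ideal of $O_S$ given by $v \notin S$.
\end{itemize}

\subsection{Basic facts}
We rely on the following known results.

\begin{theorem}
\label{tKnown}
Let $E/K$ be a non-isotrivial elliptic curve of conductor $\mathfrak{n}$.
\begin{enumerate}
\item[$(a)$] $L(E, u)$ is a polynomial in $\Z[u]$ of degree $\deg \mathfrak{n} + 4g_K - 4$, and its inverse roots have absolute value $q$.
\item[$(b)$] $(-1)^{r(E)}$ is the product of the local root numbers of $E$. The local root number is $1$ for good or non-split multiplicative reduction, and $-1$ for split multiplicative reduction. It is $\chi_v(-1)$ for the twist by $\chi_v$ of a curve with good reduction.
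\item[$(c)$] If $E(K)[2] = 0$, then $\dim_{\FF_2} \Sel_2(E) \equiv r(E) \bmod 2$.
\item[$(d)$] If $r(E) = 1$, then $E(K)$ has rank one.
\end{enumerate}
\end{theorem}

\begin{proof}
Part $(a)$ is due to Grothendieck and Deligne, see \cite[Lecture 1]{Ulm11}. For $(b)$, see \cite[\S 9]{Del73} and \cite[\S 19]{Roh}. Trihan and Yasuda \cite{TY} prove that $r(E)$ has the parity of the $2^\infty$-Selmer corank. This gives $(c)$, because the Cassels--Tate pairing of an elliptic curve is alternating and non-degenerate modulo divisible elements \cite{PS}. Part $(d)$ is contained in the Birch and Swinnerton-Dyer conjecture in analytic rank one, proved in every positive characteristic by Qiu \cite{Qiu} after work of Ulmer \cite{Ulm05}.
\end{proof}

We also need two consequences of the Riemann hypothesis. If $\psi$ is a quadratic character whose ramified places have total degree $D \geq 1$, then Weil's theorem gives
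\begin{equation}
\label{eWeil}
k \sum_{\deg v = k} \psi(v) \ll_K D q^{k/2}.
\end{equation}
If $E$ is non-isotrivial, then the symmetric square of its Tate module has no geometric coinvariants after tensoring with $\Q_2$, by Igusa's theorem \cite[Lecture 1]{Ulm11}. The trace formula and Deligne's bounds \cite{Del80} therefore give $k \sum_{\deg v = k} (a_v^2 - q_v) \ll_E q^{3k/2}$. Together with the prime number theorem, this yields
\begin{equation}
\label{eSym}
k \sum_{\deg v = k} (a_v^2 - 2q_v) = -q^{2k} + O_E(q^{3k/2}).
\end{equation}

All our twists come from the next lemma.

\begin{lemma}
\label{lChar}
Let $S$ be large and let $(\chi_v)_{v \in S}$ be local quadratic characters. Let $w \notin S$ satisfy
\begin{equation}
\label{eUnits}
\left(\frac{\epsilon}{w}\right) = \prod_{v \in S} \chi_v(\epsilon) \quad \text{for all } \epsilon \in O_S^\ast.
\end{equation}
Then there is a unique quadratic character with components $\chi_v$ at $S$ that is ramified at $w$ and unramified outside $S \cup \{w\}$.
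\end{lemma}

\begin{proof}
As $S$ is large, the id\`ele class group is the quotient of $\prod_{v \in S} K_v^\ast \times \prod_{v \notin S} O_v^\ast$ by $O_S^\ast$. The product of the $\chi_v$ with the Legendre symbol on $O_w^\ast$ descends to this quotient by \eqref{eUnits}.
\end{proof}

By Kummer theory, condition \eqref{eUnits} prescribes the Frobenius of $w$ in $\Gal(K_S/K)$. When all $\chi_v$ are trivial, it says that $w$ splits completely in $K_S$. We then denote the resulting character by $\psi_w$. The product formula for $\pi_v$ shows that
\begin{equation}
\label{eRec}
\psi_w(v) = \left(\frac{\pi_v}{w}\right) \quad \text{for all } v \notin S,
\end{equation}
where both sides vanish for $v = w$.

\subsection{Quartics}
Let $g = ax^4 + bx^3 + cx^2 + ex + f$ be a separable quartic. We recall some classical facts, for which see \cite{Fis}. The genus one curve $Y \colon y^2 = g(x)$ is a $2$-covering of its Jacobian
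\begin{equation}
\label{eJac}
E \colon y^2 = x^3 + cx^2 + (be - 4af)x + (b^2 f + ae^2 - 4acf).
\end{equation}
Its class $\alpha \in H^1(K, E[2])$ is that of the torsor formed by the roots of $g$. The group $G_K$ acts on $E[2]$ through its action on these roots and the map $S_4 \to S_3$.

If $\chi$ corresponds to $d \in K^\ast$, then $Y^\chi \colon dy^2 = g(x)$ is the $2$-covering of $E^\chi$ with the same class $\alpha$. Hence $Y^\chi$ is everywhere locally soluble exactly when $\alpha \in \Sel_2(E^\chi)$, and it has a rational point exactly when $\alpha$ comes from $E^\chi(K)$.

\begin{lemma}
\label{lLocal}
If $g$ is smooth at $v$, then $E$ has good reduction at $v$. If $g$ is nodal at $v$, then $E$ has multiplicative reduction at $v$. In both cases $Y^\chi(K_v) \neq \emptyset$ whenever $\chi$ is unramified at $v$.
\end{lemma}

\begin{proof}
Factor the reduced binary form into linear forms $\ell_1 \ell_2 \ell_3 \ell_4$, and write $[jk]$ for the determinant of $\ell_j$ and $\ell_k$. Up to sign, the differences of the roots of the reduced cubic in \eqref{eJac} are $[12][34]$, $[13][24]$ and $[14][23]$. None of these vanishes in the smooth case, and exactly one does in the nodal case. This gives the reduction types.

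For the last claim we may take $d$ to be a $v$-adic unit. The reduction of $Y^\chi$ is then either a smooth curve of genus one, or a geometrically integral curve with one node whose normalization is a conic. In the first case it has a point by the Hasse--Weil bound. In the second, at most two of the $q_v + 1$ points of the conic lie over the node. So there is always a smooth point, and Hensel's lemma applies.
\end{proof}

\section{Controlling the $2$-Selmer groups}
\label{sSelmer}
In this section $g_1, \dots, g_n$ satisfy the hypotheses of Theorem \ref{tMain}, and $X$ is everywhere locally soluble. We write $Y_i$, $E_i$ and $\alpha_i$ for the objects attached to $g_i$. By $(i)$ we have $\alpha_i \neq 0$ and $E_i(K)[2] = 0$. By $(ii)$ and Lemma \ref{lLocal}, no $E_i$ is isotrivial.

The group $A_4^n$ is generated by elements of order $3$, so it acts trivially on the quadratic subfields of the splitting field of $g_1 \cdots g_n$. Hence, for every large $S$,
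\begin{equation}
\label{eLift}
\text{each element of } A_4^n \text{ is the image of an element of } G_K \text{ fixing } K_S.
\end{equation}

\begin{proposition}
\label{pParity}
There is a quadratic character $\chi$ such that, for every $i$, the group $\Sel_2(E_i^\chi)$ contains $\alpha_i$ and has odd dimension.
\end{proposition}

\begin{proof}
Let $S$ be a large set outside of which all the $g_i$ are smooth; it contains the distinct places $w_1, \dots, w_n$. Since $X$ is smooth, $X(K_v)$ is Zariski dense, and so \eqref{eKummer} has a solution over each $K_v$. For $v \in S - \{w_1, \dots, w_n\}$, let $\chi_v$ correspond to the value of $g_1(x_1)$ at such a solution. Then every $Y_i^{\chi_v}$ has a $K_v$-point. At $w_j$ the same holds for both unramified characters, by Lemma \ref{lLocal}.

Let $\varepsilon_{i, v}$ be the local root number of $E_i^{\chi_v}$. Switching between the two unramified characters at $w_j$ changes the sign of $\varepsilon_{j, w_j}$ and leaves $\varepsilon_{i, w_j} = 1$ for $i \neq j$. We can therefore choose them so that
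\begin{equation}
\label{eSign}
\prod_{v \in S} \varepsilon_{i, v} \, \chi_v(-1) = -1 \quad \text{for all } i.
\end{equation}

Let $\sigma \in G_K$ restrict to the element of $\Gal(K_S/K)$ prescribed by \eqref{eUnits}. Using \eqref{eLift} and the transitivity of $A_4$, we may assume that $\sigma$ fixes a root of each $g_i$. By the Chebotarev density theorem there is thus a place $w \notin S$ satisfying \eqref{eUnits} such that each $g_i$ has a root in $K_w$. Let $\chi$ be the character of Lemma \ref{lChar}.

The curve $Y_i^\chi$ has points at the places in $S$ by construction, a point with $y = 0$ at $w$, and points at all other places by Lemma \ref{lLocal}. So $\alpha_i \in \Sel_2(E_i^\chi)$. The local root number of $E_i^\chi$ at $w$ is $\chi_w(-1) = \prod_{v \in S} \chi_v(-1)$, and it is $1$ outside $S \cup \{w\}$. The global root number is therefore the product \eqref{eSign}, and we conclude by parts $(b)$ and $(c)$ of Theorem \ref{tKnown}.
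\end{proof}

The following observation will be used twice.

\begin{lemma}
\label{lSilent}
Let $E/K$ have good reduction outside $S$. Let $\chi$ be locally trivial at $S$ and ramified only at places whose Frobenius has order $3$ on $E[2]$. Then $\Sel_2(E^\chi) = \Sel_2(E)$.
\end{lemma}

\begin{proof}
We compare the local conditions. They agree at $S$. At a place outside $S$ where $\chi$ is unramified, both are the group of unramified classes. At a place $w$ where $\chi$ ramifies we have $H^0(K_w, E[2]) = 0$, so $H^1(K_w, E[2]) = 0$ by local duality and the Euler characteristic formula.
\end{proof}

\begin{proposition}
\label{pDescent}
There is a quadratic character $\chi$ with $\Sel_2(E_i^\chi) = \langle \alpha_i \rangle$ for every $i$.
\end{proposition}

\begin{proof}
Among the characters satisfying Proposition \ref{pParity}, choose $\chi$ with $\sum_i \dim \Sel_2(E_i^\chi)$ minimal. Suppose that $\dim \Sel_2(E_i^\chi) \geq 3$ for some $i$, and extend $\alpha_i$ to independent elements $\alpha_i, \beta_1, \beta_2$ of this group. Put $W := E_i[2]$. Let $S$ be a large set containing the bad places of all the $E_j^\chi$, and put $M := K_S(E_1[2], \dots, E_n[2])$.

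The Sylow $3$-subgroup of $\Gal(M/K)$ is normal and has no non-zero invariants on $W$. So $H^1(\Gal(M/K), W) = 0$, and $\alpha_i, \beta_1, \beta_2$ restrict to independent homomorphisms $G_M \to W$. Their joint image is a $G_K$-submodule of $W^3$. Since $W$ is simple with endomorphism ring $\FF_2$, any proper submodule is killed by a non-trivial sum of coordinate projections. The joint image is therefore all of $W^3$.

By \eqref{eLift} there is $\sigma \in G_K$ that acts trivially on $K_S$ and on $W$, and with order $3$ on $E_j[2]$ for all $j \neq i$. After multiplying $\sigma$ by an element of $G_M$, we may assume that $\alpha_i(\sigma) = 0$ and that $\beta_1(\sigma), \beta_2(\sigma)$ form a basis of $W$. Choose $w \notin S$ whose Frobenius has all these properties. By Lemma \ref{lSilent}, twisting by $\psi_w$ does not change $\Sel_2(E_j^\chi)$ for $j \neq i$.

The local conditions for $E_i^\chi$ and $E' := E_i^{\chi \psi_w}$ agree away from $w$. Let $\mathcal{L}$ and $\mathcal{L}'$ be the respective conditions at $w$. The group $\mathcal{L}$ consists of the unramified classes, and $\Sel_2(E_i^\chi)$ surjects onto it by the choice of $w$.

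We check that $\mathcal{L} \cap \mathcal{L}' = 0$. Some element $\tau$ of inertia at $w$ acts as $-1$ on $E'[2^\infty]$. Hence $E'(K_w)[2^\infty] = W$, and this group maps onto $E'(K_w)/2E'(K_w)$. The Kummer class of $P \in W$ takes the value $P$ at $\tau$, so it is ramified unless $P = 0$.

Now let $c \in \Sel_2(E')$. By global reciprocity, its localization at $w$ is orthogonal to the image of $\Sel_2(E_i^\chi)$. It therefore lies in $\mathcal{L}^\perp \cap \mathcal{L}' = \mathcal{L} \cap \mathcal{L}' = 0$. It follows that $\Sel_2(E')$ is the kernel of $\Sel_2(E_i^\chi) \to \mathcal{L}$. This kernel contains $\alpha_i$ and has codimension $2$, which contradicts the minimality of $\chi$.
\end{proof}

\section{Signed sums over cubes}
\label{sCubes}
Let $V$ be an $\FF_2$-vector space of countably infinite dimension. From now on a \emph{coset} of $V$ means a coset of a subspace of finite index. For a function $F$ from $V$ to an abelian group, put $\Delta_b F(x) := F(x + b) - F(x)$.

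\begin{mydef}
A function $F \colon V \to \Z_2$ is \emph{admissible} if
$$
\Delta_{b_1} \cdots \Delta_{b_s} F \equiv 0 \bmod 2^s \quad \text{for all } s \geq 1 \text{ and } b_1, \dots, b_s \in V.
$$
It is \emph{nowhere null} if there is no coset on which it vanishes identically.
\end{mydef}

The product rule for $\Delta_b$ shows that the admissible functions form a ring. This ring has zero divisors, such as $1 \pm \xi$ for a non-trivial character $\xi$ of $V$.

\begin{theorem}
\label{tProduct}
If $F_1$ and $F_2$ are admissible and nowhere null, then so is $F_1 F_2$.
\end{theorem}

We first produce large sets on whose pairwise sums an admissible function has bounded valuation. The Fourier analytic step is a standard argument of Bogolyubov type.

\begin{lemma}
\label{lClique}
Let $F$ be admissible and not identically zero on a coset $C_0$. Then there are an integer $k \geq 1$ and a coset $C \subseteq C_0$, of a subspace $U$, with the following property. For every $z \in C$ and $N \geq 1$ there are $b_1, \dots, b_N \in U$ such that
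$$
F(z + b_i + b_j) \not\equiv 0 \bmod 2^k \quad \text{for all } i < j.
$$
\end{lemma}

\begin{proof}
Choose $k$ such that $f := F \bmod 2^k$ is not identically zero on $C_0$. Say that $f$ has degree at most $e$ on a coset of $U$ if all its $(e + 1)$-fold differences in directions from $U$ vanish there. The degree is always less than $k$. Among the cosets in $C_0$ on which $f$ is not identically zero, choose one on which the degree $e \geq 0$ is least. Call it $C$, and let $U$ be the underlying subspace.

For $h_1, \dots, h_e \in U$, the function $\Delta_{h_1} \cdots \Delta_{h_e} f$ is constant on $C$. Denote its value by $\Theta(h_1, \dots, h_e)$. If $U' \subseteq U$ has finite index, then $\Theta$ is not identically zero on $(U')^e$. This is clear for $e = 0$. For $e \geq 1$, the function $f$ would otherwise have degree less than $e$ on each coset of $U'$ in $C$, and it is non-zero on one of these.

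Put $\eta := 2^{-e}$, $\epsilon := (\eta/2)^{N + 1}$ and $c := \epsilon^{-2}$. We claim that there is a finite subspace $G \subseteq U$ such that $\Theta$ is not identically zero on $H^e$ for any subspace $H \subseteq G$ of codimension at most $c$. If not, write $U$ as an increasing union of finite subspaces $U_j$, and choose linear maps $\lambda_j \colon U_j \to \FF_2^c$ with $\Theta = 0$ on $(\ker \lambda_j)^e$. A subsequence converges pointwise to a linear map $\lambda \colon U \to \FF_2^c$. Then $\Theta = 0$ on $(\ker \lambda)^e$, which we have just excluded.

Let $A := \{b \in G : f(z + b) \neq 0\}$, and normalize Fourier transforms on $G$ as averages. By Parseval's identity, at most $c$ characters $\xi$ of $G$ satisfy $|\widehat{\mathbf{1}_A}(\xi)| \geq \epsilon$. Let $H$ be their common kernel, and choose $h_1, \dots, h_e \in H$ at which $\Theta$ is non-zero. For each $b \in G$, one of the $2^e$ points $b + \sum_{j \in T} h_j$ lies in $A$. So the average $a$ of $\mathbf{1}_A$ over translates of $H$ satisfies $a \geq \eta$ everywhere. Moreover, all Fourier coefficients of $\mathbf{1}_A - a$ have absolute value at most $\epsilon$.

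If $B \subseteq G$ has density $\beta \geq (\eta/2)^N$, it follows that
$$
\frac{1}{|G|^2} \sum_{b, b' \in B} \mathbf{1}_A(b + b') \geq \eta \beta^2 - \epsilon \sum_\xi |\widehat{\mathbf{1}_B}(\xi)|^2 = \eta \beta^2 - \epsilon \beta \geq \frac{\eta \beta^2}{2}.
$$
Hence $B \cap (b + A)$ has density at least $\eta \beta/2$ for some $b \in B$. Starting from $B_0 := G$, we can thus choose $b_j \in B_{j - 1}$ for $1 \leq j \leq N$ such that $B_j := B_{j - 1} \cap (b_j + A)$ has density at least $(\eta/2)^j$. For $i < j$ we then have $b_i + b_j \in A$.
\end{proof}

The last part of the next proof is an instance of Skolem's $p$-adic method.

\begin{proof}[Proof of Theorem \ref{tProduct}]
Let $C_0$ be a coset, and let $k$, $C$ and $U$ be given by Lemma \ref{lClique} for $F_1$. Since $F_2$ is nowhere null, there is $z \in C$ with $F_2(z) \neq 0$.

Let $M \geq 2$. Apply the lemma with $N$ sufficiently large in terms of $M$, and then apply Ramsey's theorem to the subsets of $\{1, \dots, N\}$ of each size up to $M$. This gives $b_1, \dots, b_M \in U$ with $F_1(z + b_1 + b_2) \not\equiv 0 \bmod 2^k$ such that
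$$
F_i\Big(z + \sum_{j \in T} b_j\Big) \equiv f_{i, M}(|T|) \bmod 2^M
$$
for $i \in \{1, 2\}$ and all $T \subseteq \{1, \dots, M\}$, where $f_{i, M}(t) := F_i(z + b_1 + \dots + b_t)$. By compactness of $\Z_2$, along a subsequence of the $M$ these functions converge pointwise to functions $f_i \colon \Z_{\geq 0} \to \Z_2$. We have
\begin{equation}
\label{eNonzero}
f_1(2) \not\equiv 0 \bmod 2^k, \qquad f_2(0) = F_2(z) \neq 0.
\end{equation}

Let $\delta$ be the forward difference operator on $\Z_{\geq 0}$. For $s \leq M$, the value $\delta^s f_{i, M}(0)$ is congruent to $\Delta_{b_1} \cdots \Delta_{b_s} F_i(z)$ modulo $2^M$. Admissibility therefore gives $\delta^s f_i(0) \in 2^s \Z_2$ for all $s$. Put $\varphi_i(t) := f_i(2t)$. Then
$$
\delta^s \varphi_i(0) = (2\delta + \delta^2)^s f_i(0) \in 4^s \Z_2.
$$
Since $4^s/s!$ tends to $0$ in $\Z_2$, Newton's formula $\varphi_i(t) = \sum_s \delta^s \varphi_i(0) \binom{t}{s}$ expresses $\varphi_i$ as a power series converging on $\Z_2$. Neither series is zero, by \eqref{eNonzero}. By Strassmann's theorem each has finitely many zeros, so $f_1(2t) f_2(2t) \neq 0$ for some integer $t \geq 0$. For $M$ far enough along our subsequence, $F_1 F_2$ is then non-zero at the point $z + b_1 + \dots + b_{2t} \in C_0$.
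\end{proof}

\section{Simultaneous non-vanishing}
\label{sSilent}
Let $E_1, \dots, E_n$ be as in Theorem \ref{tNV}, and fix a large set $S$ containing their bad places. Let $\mathcal{P}$ be the set of places $w \notin S$ that split completely in $K_S$ and whose Frobenius has order $3$ on every $E_i[2]$. If $\sigma \in G_K$ has order $3$ on every $E_i[2]$, then so does $\sigma^2$, which fixes $K_S$. Hence $\mathcal{P}$ has positive Dirichlet density.

Let $V$ be the $\FF_2$-vector space with basis $([w])_{w \in \mathcal{P}}$. For $x \in V$ put $\chi_x := \prod_{w \in \supp(x)} \psi_w$. Lemma \ref{lSilent} and Theorem \ref{tKnown}$(c)$ show that
\begin{equation}
\label{eOdd}
\Sel_2(E_i^{\chi_x}) = \Sel_2(E_i) \quad \text{and} \quad r(E_i^{\chi_x}) \text{ is odd}
\end{equation}
for all $i$ and all $x \in V$.

\subsection{Congruences for the central derivative}
\begin{proposition}
\label{pCong}
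For each $i$ there is an admissible function $F_i \colon V \to \Z_2$ such that $F_i(x) \neq 0$ if and only if $r(E_i^{\chi_x}) = 1$.
\end{proposition}

\begin{proof}
Write $E := E_i$. For each $w \in \mathcal{P}$ fix a Frobenius element $\phi_w \in G_K$, and define
$$
e_w(x) := 1 - \chi_x(\phi_w) a_w q_w^{-1} + q_w^{-1}.
$$
Frobenius has order $3$ on $E[2]$, so $a_w$ is odd and $e_w(x) \in \Z_2^\ast$. Put
$$
F_i(x) := L'(E^{\chi_x}, 1/q) \prod_{w \in \supp(x)} e_w(x)^{-1},
$$
where the derivative is taken with respect to $u$. By \eqref{eOdd}, this is non-zero exactly when the analytic rank is one.

Let $Q \subseteq \mathcal{P}$ be finite and let $V_Q \subseteq V$ be its span. Let $\mathcal{R}$ be the ring of $\Z_2$-linear combinations of characters $V_Q \to \{\pm 1\}$. A character $\xi$ satisfies $\Delta_b \xi = (\xi(b) - 1)\xi$, so the $s$-fold differences of any element of $\mathcal{R}$ are divisible by $2^s$. It therefore suffices to show that $F_i$ restricts to an element of $\mathcal{R}$.

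For $x \in V_Q$, consider
$$
L_Q(x, u) := \prod_{v \notin Q} P_v(\chi_x(v) u^{\deg v})^{-1} = L(E^{\chi_x}, u) \prod_{w \in Q - \supp(x)} P_w(\chi_x(w) u^{\deg w}).
$$
The equality holds because $E^{\chi_x}$ has additive reduction at $\supp(x)$. For $v \notin Q$ the map $x \mapsto \chi_x(v)$ is a character of $V_Q$, so the first expression shows that each coefficient of $L_Q$ lies in $\mathcal{R}$. The second shows that $L_Q$ is a polynomial in $u$. As $q$ is odd, its derivative at $1/q$ lies in $\mathcal{R}$. Since $L(E^{\chi_x}, 1/q) = 0$, this derivative equals
$$
L'(E^{\chi_x}, 1/q) \prod_{w \in Q - \supp(x)} e_w(x) = F_i(x) \prod_{w \in Q} e_w(x).
$$
Finally, $\mathcal{R}$ is the group ring of a finite $2$-group over $\Z_2$, and hence local. Each $e_w$ lies in $\mathcal{R}$ and takes odd values, so it is a unit of $\mathcal{R}$. The proposition follows.
\end{proof}

\subsection{The large sieve}
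Fix $c > 0$. Let $m$ be a large integer and let $B \subseteq \mathcal{P}$ be a set of at least $c q^m/m$ places, all of degree $m$. For a place $v$ define
$$
A(v) := \frac{1}{|B|} \sum_{w \in B} \psi_w(v).
$$

\begin{lemma}
\label{lSieve}
We have
$$
\sum_{k < 10m} k q^{-k/2} \sum_{\deg v = k} A(v)^{12} \ll_{K, S, c} 1.
$$
\end{lemma}

\begin{proof}
We begin with the tenth moment. Expand $A(v)^{10}$ as an average over $B^{10}$. The tuples in which every entry occurs an even number of times make up a proportion $O(|B|^{-5})$. For any other tuple, the product of the values $\psi_w(v)$ agrees, outside of at most ten places, with a character to which \eqref{eWeil} applies with $D \leq 10m$. So for $k < 10m$ we get
\begin{equation}
\label{eTenth}
k q^{-k/2} \sum_{\deg v = k} A(v)^{10} \ll q^{k/2} |B|^{-5} + m \ll m^5.
\end{equation}

Next we show that $A(v)$ is rarely large. Among the places outside $S$ of degree less than $10m$, let $\mathcal{V}$ consist of the $\lfloor q^{m/3} \rfloor$ with the largest values of $|A(v)|$. Put $Z := \sum_{v \in \mathcal{V}} A(v)^2$. By \eqref{eRec} and the Cauchy--Schwarz inequality,
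$$
Z^2 = \bigg(\frac{1}{|B|} \sum_{w \in B} \sum_{v \in \mathcal{V}} A(v) \left(\frac{\pi_v}{w}\right)\bigg)^2 \leq \frac{1}{|B|} \sum_{v, v' \in \mathcal{V}} A(v) A(v') \sum_{\deg w = m} \left(\frac{\pi_v \pi_{v'}}{w}\right).
$$
For $v \neq v'$, the extension $K(\sqrt{\pi_v \pi_{v'}})$ is ramified at $v$ and unramified outside $S \cup \{v, v'\}$. The inner sum is then $O(q^{m/2})$ by \eqref{eWeil}. Using $(\sum_{v \in \mathcal{V}} |A(v)|)^2 \leq |\mathcal{V}| Z$, we find
$$
Z^2 \ll Z + m q^{-m/2} |\mathcal{V}| Z \ll Z.
$$
Thus $Z \ll 1$. Consequently $A(v)^2 \ll q^{-m/3}$ for all $v \notin S \cup \mathcal{V}$ of degree less than $10m$.

Since $|A(v)| \leq 1$, the places in $S \cup \mathcal{V}$ contribute $O(|S| + Z) = O(1)$ to the sum in the lemma. By \eqref{eTenth}, the remaining places contribute $O(m^6 q^{-m/3})$.
\end{proof}

\subsection{The average rank on a coset}
\begin{proposition}
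\label{pCoset}
Each $F_i$ is nowhere null.
\end{proposition}

\begin{proof}
Let $z + U$ be a coset and put $E := E_i^{\chi_z}$. Sort the places $w \in \mathcal{P} - \supp(z)$ into finitely many classes according to the image of $[w]$ in $V/U$. Because $\mathcal{P}$ has positive density, there are $c > 0$ and a class which, for infinitely many $m$, contains at least $c q^m/m$ places of degree $m$. Take such an $m$, and let $B$ be the set of these places. Implied constants below do not depend on $m$.

For $(w_1, \dots, w_{12}) \in B^{12}$, the sum $[w_1] + \dots + [w_{12}]$ lies in $U$, as $12$ is even. Put $\chi := \psi_{w_1} \cdots \psi_{w_{12}}$. In view of \eqref{eOdd}, it is enough to show that the average of $r(E^\chi)$ over $B^{12}$ is less than $3$ for large $m$.

By Theorem \ref{tKnown}$(a)$ we can write $L(E^\chi, u) = \prod_{j = 1}^N (1 - q \gamma_j u)$ with $|\gamma_j| = 1$. Each ramified place of $\chi$ has conductor exponent $2$, so $N \leq 24m + O(1)$. The numbers $T_k := \sum_j \gamma_j^k$ are real. With $R := 10m$ we have
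\begin{equation}
\label{eFejer}
r(E^\chi) \leq \sum_{j = 1}^N \bigg| \frac{1}{R} \sum_{k = 0}^{R - 1} \gamma_j^k \bigg|^2 = \frac{N}{R} + \frac{2}{R} \sum_{k = 1}^{R - 1} \Big(1 - \frac{k}{R}\Big) T_k.
\end{equation}

Write the Euler factors of $E$ as $P_v(T) = (1 - \mu_v T)(1 - \nu_v T)$. Taking the logarithmic derivative of the Euler product gives
$$
-q^k T_k = \sum_{l \cdot \deg v = k} \deg v \cdot (\mu_v^l + \nu_v^l) \chi(v)^l.
$$
The terms with $l \geq 3$ contribute $O(q^{5k/6})$. For even $k$, the terms with $l = 2$ contribute $-q^k + O(q^{3k/4})$ by \eqref{eSym}; the error term absorbs the boundedly many places where $E$ is bad or $\chi$ ramifies. Hence
$$
T_k = \mathbf{1}_{2 \mid k} - k q^{-k} \sum_{\deg v = k} a_v \chi(v) + O(q^{-k/6}).
$$
The term $\mathbf{1}_{2 \mid k}$ contributes $1/2 + O(1/m)$ to \eqref{eFejer}.

The average of $\chi(v)$ over $B^{12}$ equals $A(v)^{12}$ for $v \notin B$, and $A(v)^{12} + O(1/|B|)$ for $v \in B$. Since $|a_v| \leq 2 q_v^{1/2}$, Lemma \ref{lSieve} shows that the sums involving $a_v$ contribute $O(1/m)$ to the average of \eqref{eFejer}. The average of $r(E^\chi)$ is therefore at most
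$$
\frac{24}{10} + \frac{1}{2} + O\Big(\frac{1}{m}\Big),
$$
which is less than $3$ for large $m$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{tNV}]
By Propositions \ref{pCong} and \ref{pCoset} and repeated use of Theorem \ref{tProduct}, the product $F_1 \cdots F_n$ is nowhere null. Every finite subset of $V$ is disjoint from some coset, so the product is non-zero at infinitely many $x \in V$. The corresponding characters $\chi_x$ are distinct, and they have the required properties by Proposition \ref{pCong} and \eqref{eOdd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
Let $\chi_0$ be given by Proposition \ref{pDescent}. The curves $E_i^{\chi_0}$ are non-isotrivial, and they have odd analytic rank by Theorem \ref{tKnown}$(c)$. An element of $G_K$ that acts as a $3$-cycle on the roots of each $g_i$ has order $3$ on every $E_i[2]$. Theorem \ref{tNV} therefore provides a character $\chi$ such that $r(E_i^\chi) = 1$ and $\Sel_2(E_i^\chi) = \langle \alpha_i \rangle$ for all $i$.

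By Theorem \ref{tKnown}$(d)$, the group $E_i^\chi(K)$ has rank one. Its image in the Selmer group is non-zero, and so contains $\alpha_i$. Thus $Y_i^\chi$ has a rational point. It is then isomorphic to $E_i^\chi$, and $Y_i^\chi(K)$ is infinite. It follows that the rational points of $Y_1^\chi \times \dots \times Y_n^\chi$ are Zariski dense.

Let $d \in K^\ast$ correspond to $\chi$, so that $Y_i^\chi$ is given by $d y_i^2 = g_i(x_i)$. Setting $z_i := d y_1 y_i$ defines a dominant rational map from this product to $X$. Hence $X(K)$ is Zariski dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cMain}]
For an index $i$ and a finite place $v$ with $q_v \geq 5$, consider the following three conditions:
\begin{enumerate}
\item[(1)] $g_i$ is nodal at $v$, and every other $g_j$ is smooth at $v$;
\item[(2)] $g_i$ reduces to an irreducible quartic;
\item[(3)] $g_i$ reduces to the product of a linear factor and an irreducible cubic, and every other $g_j$ reduces to a quartic with four distinct roots in the residue field.
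\end{enumerate}
Each holds for a proportion $\gg_n 1/q_v$ of the tuples modulo $v$. For a fixed finite set of places and $N$ large, the reductions at these places are uniformly distributed and independent. Since $\sum_v 1/q_v$ diverges, a proportion tending to $1$ of all tuples satisfy each of these $3n$ conditions at some place.

For such a tuple, (1) gives hypothesis $(ii)$ of Theorem \ref{tMain}. By (2) and (3), the Galois group of $g_i$ contains a $4$-cycle and a $3$-cycle, so it is $S_4$. By (3), the Galois group of $g_1 \cdots g_n$ contains a $3$-cycle in the $i$th factor of $S_4^n$. Its conjugates generate the $i$th copy of $A_4$. So hypothesis $(i)$ holds as well, and Theorem \ref{tMain} applies.
\end{proof}

\end{document}
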